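\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\One}{\mathbf 1}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Kc}{\mathcal K}
\newcommand{\oB}{\overline B}
\newcommand{\dist}{\operatorname{dist}}
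\newcommand{\sif}{$\sigma$\nobreakdash-field}

\begin{document}

\title{Black noise is white noise\\ up to an arbitrarily short range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A black noise, such as the scaling limit of critical percolation,
cannot be produced locally from white noise. We prove that this
obstruction vanishes when locality is relaxed by any positive
distance. Every noise without local atoms is isomorphic to Gaussian
white noise by a map that commutes with the symmetries and has,
together with its inverse, an arbitrarily short range. This holds in
all dimensions and on all homogeneous Riemannian manifolds. Moreover,
every local coupling of two such noises is a limit of isomorphisms of
this kind. In particular, near-critical percolation is a
deterministic, invertible, short-range function of critical
percolation.
\end{abstract}

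\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Independence in the continuum is not exhausted by Gaussian and Poisson
noises. There are black noises \cite{TV}, which have no linear
observables at all, and the scaling limit of critical planar
percolation is one of them \cite{SS}. Although built from independent
bits, it is not driven by the white noise over the plane
\cite[Introduction]{T3}. Adding limits of its \sif s does not help: the
noise-type completion, constructed in \cite{T1}, is as black as the
noise itself \cite[Prop.~1.10]{T2}. Little is known about isomorphisms
between black noises. Schramm and Smirnov ask whether near-critical
percolation can be obtained from critical percolation by a local
deterministic procedure \cite[after Corollary 1.20]{SS}; the usual
construction needs additional randomness.

In these statements ``local'' means that the output in a domain is read
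from the input in the same domain. Suppose instead that we may look a
distance $\eps$ beyond the domain. Two questions arise:

(a) which noises can then be converted into white noise, and back?

(b) which random couplings of two noises can be imitated by such
conversions?

Both are answered here.

Let $X$ be a connected Riemannian manifold of positive dimension, and
$G$ a closed transitive group of its isometries. Let $\Ac$ be a
$G$-invariant algebra of Borel subsets of $X$, containing arbitrarily
small neighborhoods of every point. Its elements are called
\emph{domains}. The main case is $X=\R^d$, with the group of
translations and the finite unions of half-open boxes, bounded or not.

A \emph{noise} $N$ consists of a probability space with separable
$L_2$, a strongly continuous action $g\mapsto U_g$ of $G$ by its
automorphisms, and sub-\sif s\footnote{All \sif s are taken modulo null
sets, and isomorphisms act on random variables. We write $N$ also for
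the whole \sif.} $N_A$, $A\in\Ac$, such that
\[
N_{A\cup B}=N_A\vee N_B\,,\qquad U_gN_A=N_{gA}\,,
\]
the \sif s of disjoint domains are independent, and those of bounded
domains generate the whole \sif. The $N_A$ form a noise-type Boolean
algebra in the sense of \cite{T1}. A nontrivial noise is \emph{black}
if no nonzero $f\in L_2$ satisfies
$f=\Ex(f|N_A)+\Ex(f|N_{X\setminus A})$ for all $A\in\Ac$. We call a
noise \emph{diffuse} if $N_A$ has no atoms whenever $A$ has nonempty
interior.

For an open set $O$ let $N_O$ be generated by the $N_A$ over all bounded
domains $A\subset O$, and let $O^\eps$ be the open $\eps$-neighborhood
of $O$. An \emph{$\eps$-isomorphism} $V:N\to N'$ is an isomorphism of
probability spaces that commutes with $G$ and has range $\eps$, meaning
that
\[
VN_O\subset N'_{O^\eps}\quad\text{and}\quad
V^{-1}N'_O\subset N_{O^\eps}\qquad\text{for all open } O\,.
\]

\begin{theorem1}
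The following conditions on a noise $N$ are equivalent:

(a) $N$ is diffuse;

(b) for every $\eps>0$, $N$ is $\eps$-isomorphic to the Gaussian white
noise over $X$;

(c) the same holds for some $\eps>0$.

Every black noise satisfies these conditions.
\end{theorem1}

A \emph{subnoise} of a noise $J$ is a family of \sif s $N_A\subset J_A$
that is itself a noise under the restricted action. A local coupling of
two noises is a realization of them as subnoises of a third one.

\begin{theorem2}
Let $N^1,N^2$ be diffuse subnoises of a noise $J$. Then there exist
$\eps_n\to0$ and $\eps_n$-isomorphisms $V_n:N^1\to N^2$ such that
\[
\Ex\,(V_nf_1)f_2\to\Ex\,f_1f_2\qquad
\text{for all } f_1\in L_2(N^1),\ f_2\in L_2(N^2)\,.
\]
\end{theorem2}

Thus percolation, the Brownian web, the directed landscape and white
noise over the plane are short-range recodings of each other. The
question of Schramm and Smirnov has an affirmative answer at every
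positive range, and the procedure can imitate the usual monotone
coupling as closely as one wishes. Their question at range exactly zero
is not decided here. No amenability is needed: percolation in the disc
is isomorphic to white noise as an action of
$\mathrm{PSL}_2(\R)$. See Sect.~\ref{4b}.

Without locality, Poisson actions of a wide class of amenable groups are
mutually isomorphic \cite{OW}. The closest results known to us concern
finitary isomorphisms, which read the output from a finite but random
and unbounded window: \cite{SW} for Poisson processes on $\R^d$,
\cite{Wi} on locally compact groups, and \cite{KS,Sp} for some processes
on the line. They treat specific classical processes. Here the window is
nonrandom and arbitrarily small, and the noise is arbitrary. Theorem 1
seems to be new even for the increments of Brownian motion and of a
stable process.

The proof gives $N\cong N\otimes P\cong P$, where $P$ is a Poisson noise
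of infinite rate. The second isomorphism (Sect.~\ref{sec:2}) shifts a
pile of Matheron's dead leaves \cite{Ma}. The first
(Sect.~\ref{sec:3}) hides $P$ in remote digits of $N$. It uses markers,
after Keane and Smorodinsky \cite{KeS}, and the idea of resampling
regions without disturbing the rule that selected them \cite{HLS}. The
passage to the limit is an approximate intertwining, familiar from
tensorial absorption of $C^*$-algebras \cite{Ro}. Lemma \ref{3a4} adapts
an argument of Bulinskaya \cite{Bu}. Theorem 2 is an analogue of the
density of isomorphisms among joinings of Bernoulli shifts \cite{BKS}.

\section{Noises and their isomorphisms}

\subsection{Preliminaries: geometry, automorphisms, Poisson noise}
\label{1a}

The group $G$ is a Lie group acting smoothly and properly, and an
isometry that fixes a nonempty open set pointwise is the identity. We
fix $o\in X$ and a left Haar measure $dg$. Elements of $G$ are also
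called \emph{frames}; the frame $g$ is \emph{above} the point $go$. The
frames above a compact set form a compact set. Open and closed balls are
denoted by $B(x,r)$ and $\oB(x,r)$.

A compact subset of an open set $O$ lies in a bounded domain contained
in $O$. The \sif s of pairwise disjoint open sets are jointly
independent. Ranges add under composition, and may be checked on bounded
domains instead of open sets. Independent products are denoted by
$\otimes$.

A closed subspace of $L_2$ that contains the constants and is stable
under $f\mapsto|f|$ is the $L_2$ of a \sif\ \cite[Sect.~1.1]{T1}. We
treat embeddings of probability spaces as linear isometries of $L_2$
preserving constants and absolute values. A strong limit of embeddings
is an embedding; if onto, it is an isomorphism.

If an automorphism $V$ fixes an event $E$, then $\One_EV+\One_{E^c}$
(``$V$ on $E$, the identity elsewhere'') is an automorphism. An
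automorphism of a noise $N$, not necessarily commuting with $G$,
\emph{lives on} a domain $A$ if it acts only on the first factor of
$N=N_A\otimes N_{X\setminus A}$. Automorphisms that live on disjoint
domains commute.

We need skew products. Let $\ga$ be an $\Ic$-measurable random element,
and $(V_s)$ a strongly measurable family of isomorphisms defined on a
probability space $\Jc$. Acting pointwise on
$L_2(\Ic\otimes\Jc)=L_2(\Ic;L_2(\Jc))$ we get an isomorphism $V_\ga$
that fixes $\Ic$. If $s$ runs over a compact metric space and $V_s$ is
strongly continuous in $s$, then
\begin{equation}\label{1a1}
V_\ga=\lim\sum_k\One_{\{\ga\in C_k\}}V_{s_k}
\end{equation}
strongly, along finite Borel partitions $(C_k)$ of vanishing mesh, with
$s_k\in C_k$.

By $P$ we denote the Poisson process on $G\times(0,\infty)$ with
intensity $dg\,dt$. The group acts by $g(h,t)=(gh,t)$, and $P_A$ is
generated by the points $(h,t)$ with $ho\in A$. Independent uniform
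marks may be attached to the points without changing this noise, since
the measure spaces $(0,\infty)\times[0,1]$ and $(0,\infty)$ are
isomorphic.

\subsection{Obstructions}

\begin{lemma}\label{1b1}
If $N$ is not diffuse, then $N_A$ has an atom for every bounded domain
$A$, and $N$ is not black.
\end{lemma}

\begin{proof}
Let $N_{A_0}$ have an atom, where $A_0$ has nonempty interior. Then
every sub-\sif\ of $N_{A_0}$ has an atom. A bounded domain is a finite
disjoint union of domains contained in translates of $A_0$, and a
product of atoms is an atom. This proves the first claim.

Let $\alpha(A)$ be the greatest probability of an atom of $N_A$. It is
$G$-invariant and multiplicative over disjoint unions. Many disjoint
translates of a small domain fit into a fixed bounded domain. Hence
$\alpha(A)>1/2$ for all small $A$, and the greatest atom $E_A$ is
unique. For a finite partition $A=\bigcup_iA_i$ we have
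$E_A=\bigcap_iE_{A_i}$.

The number of $i$ for which $E_{A_i}$ fails increases under refinement,
and its mean and variance do not exceed $-\log\alpha(A)$. So it
converges in $L_2$ to some $N_A$-measurable $\nu(A)$, and
$\nu(A)=\nu(A\cap B)+\nu(A\setminus B)$ for all domains $B$. Also,
$\{\nu(A)=0\}=E_A$. If $N$ is nontrivial, then $\alpha(A)<1$ for some
small $A$, and $f=\nu(A)-\Ex\,\nu(A)\ne0$ shows that $N$ is not black.
\end{proof}

\begin{remark}
The Poisson process of finite rate $\lambda$ on $\R^d$ is not
diffuse. Its greatest atom over a box $A$ has probability
$e^{-\lambda|A|}$. Comparing large boxes we see that $\lambda$ is
preserved by isomorphisms of finite range. The unbounded windows of
\cite{SW} are therefore unavoidable.
\end{remark}

\begin{remark}
Theorem 1 fails for $\eps=0$, since an isomorphism that respects the
domains exactly preserves blackness.
\end{remark}

\section{The Poisson noise absorbs every noise}
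\label{sec:2}

\subsection{Copies over a subnoise}

Throughout this section $N$ is a subnoise of a noise $J$. Neither is
assumed to be diffuse.

\begin{proposition}\label{2a1}
For every $\eps>0$ there exists an $\eps$-isomorphism
$J\otimes P\to N\otimes P$ that is the identity on $N$.
\end{proposition}

For trivial $N$ this says that $J\otimes P$ is $\eps$-isomorphic to $P$.

Take copies $J^0=J,J^1,J^2,\dots$ that share $N$ and are conditionally
independent given $N$. Both $J$ and $N$ factorize over a domain $A$ and
its complement. Therefore the joint space of the copies is the product
of the analogous spaces over $A$ and over $X\setminus A$. Let $\chi^j_A$
be its automorphism that exchanges $J^0_A$ with $J^j_A$, and fixes $N$,
the other copies, and everything outside $A$. Then
\[
\chi^j_{A\cup B}=\chi^j_A\chi^j_B\quad\text{if } A\cap B=\emptyset\,,
\qquad U_g\chi^j_AU_g^{-1}=\chi^j_{gA}\,.
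\]

Fix a domain $L\subset B(o,\eps)$ that is a neighborhood of $o$. The
space $J_L\otimes[0,1]$ is conditionally atomless over $N_L$. By
Rokhlin's theorem \cite[\S4]{Rk}, it is generated by $N_L$ and an
independent uniform variable. Thus there is an isomorphism
\begin{equation}\label{2a2}
N_L\otimes[0,1]\cong J_L\otimes[0,1]
\end{equation}
identical on $N_L$. Conjugating it by $U_g$ we get such an isomorphism
for every $gL$. In words: given $N$, a uniform mark encodes a copy of $J$
over $gL$ together with a spare uniform mark.

\subsection{Dead leaves}

\begin{proof}[Proof of Proposition \ref{2a1}]
We use the marked version of $P$. Let $s=\{(g_j,t_j):j\ge1\}$ be its
unmarked points, enumerated measurably. Call $L_j=g_jL$ a \emph{leaf} and
$t_j$ its time. Put also $L_0=X$, $t_0=0$. Almost surely the times are
distinct and, for every $T$, each bounded set meets finitely many leaves
with $t_j\le T$ and is covered by finitely many leaves with $t_j>T$. We
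condition on such an $s$.

Applying \eqref{2a2} to every mark we identify
\begin{equation}\label{2b1}
\begin{aligned}
J\otimes(\text{marks})&=\Bigl(\bigvee_{i\ge0}J^i_{L_i}\Bigr)
 \otimes(\text{spare marks})\,,\\
N\otimes(\text{marks})&=\Bigl(\bigvee_{j\ge1}J^j_{L_j}\Bigr)
 \otimes(\text{spare marks})\,.
\end{aligned}
\end{equation}
(The last join contains $N$, since finitely many leaves cover any bounded
set.)

For $t_i<t_j$ let $A_{ij}$ be the set of points of $L_i\cap L_j$ that
belong to no leaf with time strictly between $t_i$ and $t_j$. It is a
domain. For fixed $j\ge1$ the nonempty sets $A_{ij}$ are a finite
partition of $L_j$. For fixed $i\ge0$ they are a partition of $L_i$,
finite if $i\ge1$ and locally finite if $i=0$. Hence the first join in
\eqref{2b1} is generated by the \sif s $J^i_{A_{ij}}$, and the second by
the \sif s $J^j_{A_{ij}}$.

Apply to a random variable the exchanges $\chi^k_{L_k}$, $1\le k\le n$,
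in the order of increasing time $t_k$. Let $n\ge i,j$, and follow a
variable measurable with respect to $J^i_{A_{ij}}$. It stays in place
until leaf $i$ moves it to copy $0$ (for $i=0$ it is already there). The
leaves with times between $t_i$ and $t_j$ miss $A_{ij}$. Leaf $j$ moves
it to copy $j$, where it remains. Therefore, as $n\to\infty$, these
products converge strongly to an isomorphism
\[
V_s:J\otimes(\text{marks})\to N\otimes(\text{marks})\,.
\]
It fixes $N$ and the spare marks, and sends each $J^i_{A_{ij}}$ onto
$J^j_{A_{ij}}$ by the identification of the copies.

In terms of the original marks, $\chi^k_{L_k}$ is the conjugate by
$U_{g_k}$ of one fixed automorphism of $J\otimes[0,1]$, applied to $J$
and the $k$-th mark. So it is continuous in $g_k$, and $V_s$ is
measurable in $s$. The skew product is an isomorphism
$V:J\otimes P\to N\otimes P$ that fixes $N$. The description of $V_s$ by
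the sets $A_{ij}$ does not depend on the enumeration and is covariant,
so $V$ commutes with $G$.

The image of a variable of $J_A$ is determined by the leaves that meet
$A$, their marks, and $N$ on these leaves. The image of the $i$-th mark
is determined in the same way by the leaves that meet $L_i$. The preimage
of the $j$-th mark is determined by the leaves that meet $L_j$, their
marks, and $J$ on these leaves. Thus $V$ has range $3\eps$, and $\eps$
was arbitrary.
\end{proof}

\section{A diffuse noise absorbs the Poisson noise}
\label{sec:3}

Throughout this section $N$ is a diffuse noise and $Z=N\otimes P$. Our
goal is Proposition \ref{3d2}, an $\eps$-isomorphism $N\to Z$.

\subsection{A random field without ties}

First we need a local and covariant way to single out frames, using $N$
alone.

\begin{proposition}\label{3a1}
Let $r>0$, and let finitely many nonempty compact subsets of $G$ be
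given. There exists a random continuous function $\xi:G\to\R$ such that
$\xi_g=U_g\xi_e$, the variable $\xi_e$ is $N_{B(o,r)}$-measurable, and
almost surely $\xi$ has a unique maximizer on each of the given sets.
\end{proposition}

The proof follows two lemmas. Given a bounded domain $D$, an
$N_D$-measurable $\phi$ with values in $[0,1]$, and a smooth compactly
supported probability density $\rho$ on $G$, put
\[
\eta_g=\int\rho(g^{-1}h)\,U_h\phi\,dh\,,
\]
using a jointly measurable version of $U_h\phi$. Then $\eta_g=U_g\eta_e$,
the function $\eta$ is smooth, and its first and second derivatives along
left-invariant vector fields are bounded by nonrandom constants. We call
$\eta$ a \emph{probe in} an open set $O$ if $hD\subset O$ for all $h$ in
the support of $\rho$. In this case $\eta_g$ and the derivatives of
$\eta$ at $g$ are $N_{gO}$-measurable.

Let $v$ be a left-invariant vector field and $|\partial_v^2\eta|\le M$.
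For all $g\in G$, $a\in\R$ and $c,\de>0$,
\begin{equation}\label{3a2}
\Prob\bigl(|\eta_g-a|\le\de,\ |\partial_v\eta_g|\ge c\bigr)
\le 8M\de/c^2\,.
\end{equation}
Indeed, consider the curve $g\exp(tv)$, $0\le t\le c/(2M)$. If
$|\partial_v\eta|\ge c$ somewhere on it, then $|\partial_v\eta|\ge c/2$
everywhere on it. So the set of $t$ at which the event occurs has length
at most $4\de/c$. The probability of the event does not depend on $t$,
and Fubini's theorem gives \eqref{3a2}.

Choose countably many bounded domains $D$ with nonempty interior, among
them arbitrarily small neighborhoods of every point. For each, choose an
$N_D$-measurable $\phi_D$ distributed uniformly on $[0,1]$. Choose
densities $\rho_m$ whose supports shrink to $e$, and a countable dense
set $G_0\subset G$. Let $\eta^{D,m}$ be the field made from $\phi_D$ and
$\rho_m$. The field $g\mapsto\eta^{D,m}_{gk}$ is made from $\phi_D$ and
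$\rho_m(k^{-1}\cdot)$. Denote by $\Fc$ the countable family of all these
fields, for $k\in G_0$, that are probes in $B(o,r)$.

\begin{lemma}\label{3a3}
Almost surely, for every nonempty open $O\subset B(o,r)$ and every
$g\in G$, some $\eta\in\Fc$ is a probe in $O$ and has nonzero
differential at $g$.
\end{lemma}

\begin{proof}
We may fix $O$ from a countable base. Choose $x\in O$, an open set
$O_1\ni x$ and a connected open $W\ni e$ such that $WWO_1\subset O$. For
$D\subset O_1$, $k\in G_0\cap W$ and $m$ so large that $\rho_m$ is
supported in $W$, the field $g\mapsto\eta^{D,m}_{gk}$ is a probe in $O$.
If all their differentials vanish at some $g$, then by continuity each of
these $\eta^{D,m}$ is constant on $gW$, hence on a member $W'$ of a
countable base of $G$.

For a fixed $W'$ this has probability zero. Indeed, take $g_1,g_2\in W'$
with $g_1x\ne g_2x$, and $D\subset O_1$ with
$g_1D\cap g_2D=\emptyset$. The variables $U_{g_i}\phi_D$, $i=1,2$, are
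independent and uniform, so they differ almost surely. They are the
limits in $L_2$ of $\eta^{D,m}_{g_i}$ as $m\to\infty$.
\end{proof}

\begin{lemma}\label{3a4}
Almost surely, for all $g\ne g'$ there exists $\eta\in\Fc$ with
$\eta_g\ne\eta_{g'}$.
\end{lemma}

\begin{proof}
Let $n=\dim G$ and $l=2n+1$. Fix $g_0\ne g'_0$. The points moved by
$g_0^{-1}g'_0$ form a dense open set. So there are
$x_1,\dots,x_l\in B(o,r)$ such that the $2l$ points $g_0x_i$, $g'_0x_i$
are distinct. Choose open sets $O_i\subset B(o,r)$ containing $x_i$, and
compact neighborhoods $C$ of $g_0$ and $C'$ of $g'_0$, such that the $2l$
sets $CO_i$, $C'O_i$ are disjoint. Countably many sets $C\times C'$ cover
the complement of the diagonal, so it suffices to treat one of them.

Suppose that $\Fc$ does not separate some $(g,g')\in C\times C'$. By
\ref{3a3} there are probes $\eta^i\in\Fc$ in $O_i$, vectors $v_i$ from a
fixed basis of the Lie algebra, and a rational $c>0$ such that
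\[
\eta^i_g=\eta^i_{g'}\,,\quad|\partial_{v_i}\eta^i_g|\ge2c
\qquad(i=1,\dots,l)\,.
\]
We may fix $\eta^i,v_i,c$, as there are countably many choices. Take a
$\de$-net of $C\times C'$ with $O(\de^{-2n})$ points. For small $\de$,
some point $(h,h')$ of the net satisfies
\[
|\eta^i_h-\eta^i_{h'}|\le M'\de\,,\quad|\partial_{v_i}\eta^i_h|\ge c
\qquad(i=1,\dots,l)\,,
\]
with a nonrandom constant $M'$. The \sif s $N_{hO_i}$, $N_{h'O_i}$ are
independent. By \eqref{3a2}, for given $(h,h')$ the last event has
probability $O(\de^l)$. The union bound gives $O(\de^{l-2n})\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{3a1}]
Enumerate $\Fc$ as $\eta^1,\eta^2,\dots$ and put
$\xi=\sum_j2^{-j}c_j\eta^j$ with $c_j\in[0,1]$. The series converges
uniformly. Fix a realization satisfying \ref{3a4}, and a compact set $K$.
The maximum of $\xi$ on $K$ is a convex function of $c_j$, and every
maximizer $g$ gives it a supporting line of slope $2^{-j}\eta^j_g$. At a
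point of differentiability all maximizers thus have the same value of
$\eta^j$. Hence, for almost every sequence $(c_j)$ with respect to the
product of Lebesgue measures, the maximizer is unique. By Fubini's
theorem some nonrandom sequence $(c_j)$ works almost surely.
\end{proof}

\subsection{Markers}
\label{3b}

Let $r>0$ be small. Then there are points at distances $10r$ and $20r$
from $o$, and each closed ball of radius $110r$ can be covered by $k$
closed balls of radius $r$, where $k$ does not depend on $r$.

Take $x_0$ with $d(o,x_0)=10r$, and apply \ref{3a1} to the sets of frames
above
\[
\oB(o,r)\,,\qquad\oB(o,5r)\,,\qquad\oB(o,r)\cup\oB(x_0,r)\,.
\]
The maxima of $\xi$ above $\oB(o,r)$ and above $\oB(x_0,r)$ are
independent, identically distributed and almost surely distinct. So their
law has no atoms, and there is a level $a$ that they exceed with
probability $p=1/(2k)$. Call a frame $g$ \emph{high} if $\xi_g>a$.

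\begin{definition}
A \emph{marker} is a high frame $g$ such that

(a) $\xi_h<\xi_g$ for all $h\ne g$ with $d(ho,go)\le100r$;

(b) there is no high frame $h$ with $10r\le d(ho,go)\le100r$.
\end{definition}

Distinct markers are above points more than $100r$ apart. The markers
form a stationary point process, determined by the continuous function
$\max(\xi,a)$. The markers above a bounded set are determined by $N$ on
its $101r$-neighborhood.

\begin{lemma}\label{3b2}
For every $\eps>0$, the probability that there is no marker above
$\oB(o,\eps)$ tends to $0$ as $r\to0$.
\end{lemma}

\begin{proof}
Consider the event that there is a high frame above $\oB(x,r)$, but none
above the shell $\{5r\le d(\cdot,x)\le110r\}$. The shell is covered by at
most $k$ balls of radius $r$, each at distance at least $2r$ from
$\oB(x,r)$. By independence the event has probability at least
$p-kp^2=p/2$. On this event the unique maximizer of $\xi$ above
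$\oB(x,5r)$ is a marker.

The event belongs to $N_{B(x,111r)}$. As $r\to0$, the ball $B(o,\eps/2)$
contains more and more points $x$ at mutual distances at least $222r$.
Their events are independent, and $p$ does not depend on $r$.
\end{proof}

\subsection{An exchange at every marker}
\label{3c}

We keep $r$ and the markers fixed, and take $T>0$. Choose $z\in X$ with
$d(z,o)=20r$, and put
\[
S=\{(h,t):ho\in B(z,r),\ t>T\}\,.
\]
Call $gS$ the \emph{store} of a marker $g$. Distinct markers have
disjoint stores. Let $\Kc$ be the \sif\ generated by $N$ and the points
of $P$ in the stores.

\begin{proposition}\label{3c1}
There exist $130r$-isomorphisms $\Psi_m:Z\to Z$ such that, as
$m\to\infty$,

(a) $\Psi_m\phi\to\phi$ for all $\phi\in L_2(N)$;

(b) $\dist\bigl(f,\Psi_mL_2(N)\bigr)\to0$ for all $f\in L_2(\Kc)$.
\end{proposition}

\begin{proof}
\emph{Step 1: one nonrandom place.} Let $\zeta$ be the restriction of $P$
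to $S$. Take a domain $D\subset B(z,r)$ with nonempty interior. Being
separable and atomless, $N_D$ is generated by independent random elements
$u_1,u_2,\dots$, each distributed like $\zeta$. Let $\tau_m$ be the
involution of $Z$ that exchanges $u_m$ and $\zeta$, and fixes the other
$u_j$, the \sif\ $N_{X\setminus D}$, and $P$ outside $S$. Clearly
$\tau_m\phi\to\phi$ for $\phi\in L_2(N)$.

Let $q$ be the event that there is no high frame above $\oB(z,2r)$. Then
$q\in N_{B(z,3r)}$, and $\Prob(q\setminus\tau_mq)\to0$. Let $\si_m$ be
$\tau_m$ on the $\tau_m$-invariant event $q\cap\tau_mq$, and the identity
elsewhere. It is an involution that lives on a domain contained in
$B(z,4r)$, and $\si_m\phi\to\phi$ for $\phi\in L_2(N)$.

The point of this modification is that $\si_m$ fixes $\max(\xi_h,a)$ for
every $h$. If $d(ho,z)\ge2r$, then $\xi_h$ is
$N_{X\setminus D}$-measurable. Otherwise $\max(\xi_h,a)$ and its image
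under $\tau_m$ both equal $a$ on $q\cap\tau_mq$. The same invariance
holds for the involutions $\si_{m,g}=U_g\si_mU_g^{-1}$.

\smallskip
\emph{Step 2: one random place.} For $y\in X$ let $\ga_y$ be the
maximizer of $\xi$ above $\oB(y,r)$. It is almost surely unique, and
$N_{B(y,2r)}$-measurable. Take a domain $A_y$ with
$B(y,5r)\subset A_y\subset B(y,6r)$. For $g$ above $\oB(y,r)$ the
involution $\si_{m,g}$ lives on a domain inside
$B(y,25r)\setminus A_y$. So the skew product
\[
\Theta_y=\si_{m,\ga_y}
\]
over $Z_{A_y}$ is well defined. It is an involution that lives on a
domain contained in $B(y,26r)$. Formula \eqref{1a1} shows that:
\begin{itemize}
\item $\Theta_y$ fixes $\max(\xi,a)$, hence all events defined by the
markers;
\item $U_g\Theta_yU_g^{-1}=\Theta_{gy}$;
\item $\Theta_yf=\Theta_{y'}f$ on the event $\{\ga_y=\ga_{y'}\}$, for all
$f$.
\end{itemize}
Also $\Theta_y\phi\to\phi$ as $m\to\infty$ for $\phi\in L_2(N)$. For
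products of bounded variables from $N_{A_y}$ and $N_{X\setminus A_y}$
this follows by dominated convergence, and such products span a dense
subspace.

\smallskip
\emph{Step 3: all the markers.} Take a locally finite Borel partition of
$X$ into sets $Y$, each contained in a ball $\oB(y,r)$, $y=y(Y)$. Let
$E_Y$ be the event that there is a marker above $Y$. On $E_Y$ this marker
is unique and equals $\ga_y$. Let $\Psi_Y$ be $\Theta_y$ on $E_Y$ and the
identity elsewhere.

These involutions commute. Indeed, let $Y\ne Y'$. If $d(y,y')\le90r$,
then the invariant events $E_Y$, $E_{Y'}$ are disjoint. Otherwise
$\Theta_y$ and $\Theta_{y'}$ live on disjoint domains, and both fix $E_Y$
and $E_{Y'}$.

If $A$ is a bounded domain and $f\in L_2(Z_A)$, then $\Psi_Yf=f$ unless
$d(y,A)<26r$. So
\[
\Psi_mf=\prod_Y\Psi_Yf
\]
is in effect a finite product. Expanding it we get a sum of terms
$\One_E\prod\Theta_yf$, where $E$ specifies which of the finitely many
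relevant events $E_Y$ occur. Since $E_Y\in N_{B(y,102r)}$, the result is
$Z_{A^{130r}}$-measurable. Thus $\Psi_m$ extends to an involutive
automorphism of $Z$ of range $130r$.

Splitting a set $Y$ into pieces, with the same $y$, does not change
$\Psi_m$. Neither does replacing $y$ by another admissible point $y'$,
because $\ga_y=\ga_{y'}$ on $E_Y$. Passing to a common refinement we see
that $\Psi_m$ does not depend on the partition. The automorphism
$U_g\Psi_mU_g^{-1}$ is the one obtained from the translated
partition. Hence $\Psi_m$ commutes with $G$.

For $\phi\in L_2(N_A)$ we have
$\|\Psi_m\phi-\phi\|\le\sum\|\Theta_y\phi-\phi\|$, a finite sum whose
range does not depend on $m$. This gives (a).

\smallskip
\emph{Step 4: reading the stores.} For $g$ above $\oB(y,r)$, the random
elements $U_gu_m$, $U_g\zeta$ and the events $U_gq$, $U_g\tau_mq$ belong
to $Z_{X\setminus A_y}$, which is independent of $\ga_y$. So we may
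substitute $g=\ga_y$. Denote the results by $u^y_m$, $\zeta^y$, $q^y$,
$q^y_m$. Then
\[
\Theta_yu^y_m=\zeta^y\ \text{ on } q^y\cap q^y_m\,,\qquad
\Prob(q^y\setminus q^y_m)=\Prob(q\setminus\tau_mq)\to0\,.
\]
On $E_Y$, the element $\zeta^y$ records the points of $P$ in the store of
the marker above $Y$. Also $E_Y\subset q^y$, by condition (b) in the
definition of a marker.

The element $u^y_m$ is $N_{B(y,26r)}$-measurable. It is fixed by
$\Psi_{Y'}$ if $d(y,y')>90r$, and the remaining $\Psi_{Y'}$, $Y'\ne Y$,
are inactive on $E_Y$. So $\Psi_mu^y_m=\Theta_yu^y_m$ on $E_Y$, and for
every bounded measurable function $b$,
\[
\Psi_m\bigl(\One_{E_Y}b(u^y_m)\bigr)\to\One_{E_Y}b(\zeta^y)
\quad\text{in } L_2\,.
\]

The functions $f$ with $\dist(f,\Psi_mL_2(N))\to0$ form a closed subspace
that contains the constants and is stable under $f\mapsto|f|$. So it is
the $L_2$ of a \sif. It contains $L_2(N)$ by (a), and all the functions
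$\One_{E_Y}b(\zeta^y)$. These generate $\Kc$, which proves (b).
\end{proof}

\subsection{Absorption}

\begin{lemma}\label{3d1}
Let $f\in L_2(Z)$, let $\Phi\subset L_2(N)$ be finite, and
$\eps,\de>0$. There exists an $\eps$-isomorphism $\Psi:Z\to Z$ such that
\[
\|\Psi\phi-\phi\|\le\de\ \text{ for } \phi\in\Phi\,,\qquad
\dist\bigl(f,\Psi L_2(N)\bigr)\le\de\,.
\]
\end{lemma}

\begin{proof}
It is enough to achieve range $4\eps$. By approximation we may assume that
$f$ is a bounded function of $N$ and of the points of $P$ in
$C\times(0,T]$, where $C\subset G$ is compact, of Haar measure $|C|$. Take
a small $r<\eps/130$, and use the markers and stores of Sections \ref{3b}
and \ref{3c}. We first move the relevant points into the stores.

Let $G_\eps$ be the set of frames above $\oB(o,\eps)$. The set
$G_\eps\times(0,T]$ has finite measure, while $S$ has infinite
measure. Fix a Borel injection $\iota$ of the former into the latter that
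preserves the measure onto its image. Fix also a Borel linear order on
$G$.

Consider a point $w=(h,t)$ with $t\le T$. If there are markers $g$ with
$d(go,ho)\le\eps$, assign $w$ to the one for which $h^{-1}g$ is least, and
exchange $w$ with $g\,\iota(g^{-1}w)\in gS$. Leave all other points in
place. The stores are disjoint and lie above the level $T$. So, given $N$,
this is a measure preserving involution of $G\times(0,\infty)$. Applying
it to the points of $P$ we get an involutive automorphism $R$ of $Z$ that
fixes $N$ and commutes with $G$. A point moves by at most $\eps+21r$, and
its move is determined by the markers within distance $2\eps+21r$. Hence
$R$ has range $3\eps$.

Let $\beta$ be the probability in \ref{3b2}. By stationarity and the
independence of $N$ and $P$, the probability that $P$ has an unassigned
point in $C\times(0,T]$ is at most $T|C|\beta$. If there is no such point,
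then $Rf$ is determined by $N$ and the points of $P$ in the stores. Thus
\[
\dist\bigl(Rf,L_2(\Kc)\bigr)\le2\|f\|_\infty\,(T|C|\beta)^{1/2}\,,
\]
which is less than $\de$ for small $r$. Fix such an $r$. By \ref{3c1}, for
large $m$ we have $\dist(Rf,\Psi_mL_2(N))\le\de$ and
$\|\Psi_m\phi-\phi\|\le\de$ for $\phi\in\Phi$. Since $R$ is an involution
that fixes $N$, we may take $\Psi=R\Psi_m$.
\end{proof}

\begin{proposition}\label{3d2}
Let $\Phi\subset L_2(N)$ be finite, and $\eps,\de>0$. There exists an
$\eps$-isomorphism $V:N\to N\otimes P$ such that $\|V\phi-\phi\|\le\de$
for all $\phi\in\Phi$.
\end{proposition}

\begin{proof}
Let $(\phi_k)$ be dense in $L_2(N)$, and let $(f_k)$ be a sequence every
tail of which is dense in $L_2(Z)$. By \ref{3d1} we can choose inductively
$2^{-k}\eps$-isomorphisms $\Psi^{(k)}:Z\to Z$ and elements
$\psi_k\in L_2(N)$ such that, with $V_k=\Psi^{(1)}\cdots\Psi^{(k)}$ and
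$V_0$ the identity,
\begin{gather*}
\|\Psi^{(k)}\phi-\phi\|\le2^{-k}\de\quad\text{for }
 \phi\in\Phi\cup\{\phi_j,\psi_j:j<k\}\,,\\
\|V_{k-1}^{-1}f_k-\Psi^{(k)}\psi_k\|\le2^{-k}\de\,.
\end{gather*}
Since $\|V_k\phi-V_{k-1}\phi\|=\|\Psi^{(k)}\phi-\phi\|$, the operators
$V_k$ converge strongly on $L_2(N)$ to an embedding
$V:L_2(N)\to L_2(Z)$. It commutes with $G$ and moves the elements of
$\Phi$ by at most $\de$. Further,
\[
\|f_k-V\psi_k\|\le\|f_k-V_k\psi_k\|+\|V_k\psi_k-V\psi_k\|
\le2\cdot2^{-k}\de\,.
\]
So the image of $V$ is dense, and $V$ is an isomorphism.

Each $V_k$ has range $\eps$, whence $VN_O\subset Z_{O^\eps}$. Conversely,
let $f\in L_2(Z_O)$ and $\phi=V^{-1}f\in L_2(N)$. Then
$\|V_k^{-1}f-\phi\|=\|f-V_k\phi\|\to0$. So $\phi$ is measurable with
respect to $Z_{O^\eps}=N_{O^\eps}\otimes P_{O^\eps}$. Being also
$N$-measurable, it is $N_{O^\eps}$-measurable.
\end{proof}

\section{The isomorphism theorems}

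\subsection{Proofs}

\begin{proof}[Proof of Theorem 2]
Let $\Phi_i\subset L_2(N^i)$ be finite, $i=1,2$, and $\eps,\de>0$. Compose
the isomorphism $N^i\to N^i\otimes P$ of \ref{3d2} with the inverse of the
isomorphism $J\otimes P\to N^i\otimes P$ of \ref{2a1}. The latter fixes
$N^i$. We get $2\eps$-isomorphisms
\[
T_i:N^i\to J\otimes P\,,\qquad\|T_if-f\|\le\de\ \text{ for }
f\in\Phi_i\,.
\]
Then $V=T_2^{-1}T_1$ is a $4\eps$-isomorphism $N^1\to N^2$, and for
$f_i\in\Phi_i$,
\[
|\langle Vf_1,f_2\rangle-\langle f_1,f_2\rangle|
=|\langle T_1f_1,T_2f_2\rangle-\langle f_1,f_2\rangle|
\le\de\,(\|f_1\|+\|f_2\|)\,.
\]
It remains to let $\eps,\de\to0$ while the sets $\Phi_i$ increase to dense
subsets.
\end{proof}

\begin{proof}[Proof of Theorem 1]
The Gaussian white noise $W$ is diffuse. So (a) implies (b) by Theorem 2,
applied to $J=N\otimes W$. Clearly (b) implies (c). Under (c), take a ball
$O$ and a bounded domain $A\supset O^\eps$. The \sif\ $N_A$ contains the
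atomless \sif\ $V^{-1}W_O$, so it is atomless, and \ref{1b1} gives (a).
The last claim is also contained in \ref{1b1}.
\end{proof}

\subsection{Consequences}
\label{4b}

The scaling limits of critical percolation \cite{SS}, the Brownian web
\cite{EF} and the directed landscape \cite{GGH} are black noises over
$\R^2$, with rectangles as domains and translations as symmetries.
Theorem 1 gives the following.

\begin{corollary}
These noises are $\eps$-isomorphic to the white noise over $\R^2$, and to
each other, for every $\eps>0$.
\end{corollary}

Now consider site percolation on the triangular lattice. The standard
monotone coupling of the critical and a near-critical configuration has a
translation invariant scaling limit $(\omega_0,\omega_\lambda)$
\cite{GPS2}. Its restrictions to disjoint open sets are independent, and
each of the two components is a noise \cite[Corollary 1.20]{SS}. So the
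pair generates a noise $J$ in which they are subnoises. They are diffuse,
since each box carries infinitely many independent crossing events whose
probabilities are bounded away from $0$ and $1$. Theorem 2 applies.

\begin{corollary}
There exist measurable maps $F_n$, invertible almost everywhere and
commuting with translations, such that $F_n(\omega_0)$ is distributed
exactly like $\omega_\lambda$, the ranges of $F_n$ and $F_n^{-1}$ tend to
$0$, and $(\omega_0,F_n(\omega_0))$ converges in distribution to
$(\omega_0,\omega_\lambda)$.
\end{corollary}

Let $X$ be the unit disc with the hyperbolic metric,
$G=\mathrm{PSL}_2(\R)$, and $\Ac$ the algebra generated by hyperbolic
balls. The critical scaling limit in the disc is $G$-invariant (see
\cite[Sect.~2]{GPS1} and the references there), and it factorizes along
finite unions of circles \cite{SS}. So it is a diffuse noise.

\begin{corollary}
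The action of $\mathrm{PSL}_2(\R)$ on critical percolation in the disc is
isomorphic to its action on the white noise of hyperbolic area. The
isomorphism may be taken of arbitrarily short hyperbolic range.
\end{corollary}

Finally we return to the strong operator topology on \sif s, used in
\cite{T1} to define the completion. Taking limits within one classical
noise gives nothing nonclassical \cite[Prop.~1.10]{T2}. Letting the
classical noise vary gives every diffuse noise.

\begin{corollary}
Let $N$ be a diffuse noise over $\R^d$, on boxes. There exist Gaussian
white noises $W^n$ on the same probability space, with the same shifts and
each generating the whole \sif, such that $W^n_A\to N_A$ for every bounded
box $A$.
\end{corollary}

\begin{proof}
Put $W^n=V_n^{-1}W$, where $V_n:N\to W$ is an $\eps_n$-isomorphism and
$\eps_n\to0$. Moving each face of $A$ inward, or outward, by $2\eps_n$ we
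get boxes $A_n^\mp$ with $N_{A_n^-}\subset W^n_A\subset N_{A_n^+}$. The
conditional expectation given a box is the product of the conditional
expectations given $2d$ half-spaces \cite[Sect.~2.1]{T1}. Each of these
depends continuously on the position of the face, by the continuity of the
shifts. So both $N_{A_n^-}$ and $N_{A_n^+}$ tend to $N_A$, and so does the
\sif\ between them.
\end{proof}

\end{document}
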